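\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[textwidth=16cm,hmarginratio=1:1]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\f}{\mathbf f}
\newcommand{\B}{\mathbf B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\HOM}{\operatorname{HOM}}

\title[Cluster monomials and positivity]{Cluster monomials and positivity for canonical bases of modified quantum groups}
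\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the dual canonical basis of the coordinate ring of a simply connected semisimple group contains all cluster monomials, as conjectured by Fomin and Zelevinsky. We obtain the same result for quantum cluster monomials, and for double Bruhat cells in Kac--Moody groups. We also prove Lusztig's positivity conjecture for the canonical basis of the modified quantum group, for every symmetric generalized Cartan matrix. Both proofs thicken the Cartan matrix and move the problem into one half of a larger quantum group.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lusztig constructed a canonical basis $\dot\B$ of the modified quantum group $\dot U$ \cite{Lu}. In finite type, its dual specializes to the \emph{dual canonical basis} of $\C[G]$, where $G$ is the simply connected group. We study two conjectures about these bases. When they introduced cluster algebras, Fomin--Zelevinsky conjectured that $\C[G]$ has a cluster structure whose cluster monomials lie in the dual canonical basis \cite{FZ1}. Lusztig conjectured that the structure constants of $\dot\B$ are positive for every symmetric Cartan datum \cite[25.4.2]{Lu}. The analogues of both statements for one half of a quantum group are theorems \cite{KKKO,Q1,Mc,Lu}.

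The cluster structure was constructed on double Bruhat cells by Berenstein--Fomin--Zelevinsky \cite{BFZ} and extended to Kac--Moody groups by Williams \cite{Wi}. For its quantization and its extension to $G$, see \cite{BZ,GY1,QY,OQY}. Qin constructed common triangular bases of these cluster algebras \cite{Q2}. They contain the cluster monomials, but they are defined through the cluster structure, and to our knowledge they have not been compared with $\dot\B$. Positivity of multiplication in $\dot U$ was proved in type $ADE$ by Webster \cite{W1}. Fang--He proved it in symmetric Kac--Moody type when one factor lies in a special class of basis elements \cite{FH}.

Our starting point is the work of Bi \cite{Bi}, who obtains cluster structures on bosonic extensions from a larger unipotent coordinate ring, using the thickening of Bao--He \cite{BH} and Qin \cite{Q2}. As he points out \cite[Remark~5.6]{Bi}, such a realization does not by itself locate cluster monomials in a canonical basis defined beforehand. We carry out this comparison of bases for the group. We use the realization of tensor products inside a larger quantum group, due to Li \cite{Li}, Fang--Lan \cite{FL} and Fang--He \cite{FH}. The idea of approaching a lowest weight module through its Demazure submodules comes from \cite{FH}.

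There are two difficulties. First, that realization concerns one tensor product at a time, while cluster monomials involve the whole ring. We show that the realizations for all weights come from one isomorphism between a double Bruhat cell and a unipotent cell, and that this isomorphism respects every mutation. Second, the realization records the action of $U^-$ but not that of a general element of $\dot\B$. We repeat the thickening inside the Kac--Moody $2$-category, where it controls all morphisms of small degree.

\medskip
Let $C=(c_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix. Attach a new vertex $i'$ to each $i\in I$ by a simple edge, and put $c=\prod_i s_{i'}$. For statements about groups we assume $\det C\ne0$; every $C$ is a principal submatrix of such a matrix. Let $G$ be the simply connected Kac--Moody group, and let $G^{u,v}=B^+uB^+\cap B^-vB^-$ be a double Bruhat cell. Write $\mathcal B^{u,v}$ for the set of nonzero restrictions of dual canonical basis elements to $G^{u,v}$, multiplied by Laurent monomials in the frozen variables.

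\begin{theorem}[Theorem~\ref{thm:comparison}]
The cell $G^{u,v}$ is isomorphic to the unipotent cell of $ucv^{-1}$ in the thickened group. The set $\mathcal B^{u,v}$ is a basis of $\C[G^{u,v}]$, and the isomorphism carries it onto the dual canonical basis of the unipotent cell.
\end{theorem}

\begin{theorem}[Theorems~\ref{thm:cluster} and~\ref{thm:quantum}]
Every cluster monomial of $\C[G^{u,v}]$ belongs to $\mathcal B^{u,v}$. If $G$ is of finite type, every cluster monomial of the open cell $G^{w_0,w_0}$ is an element of the dual canonical basis of $\C[G]$. In this case every quantum cluster monomial belongs to the dual of $\dot\B$, up to a power of $q^{1/2}$.
\end{theorem}

The next result makes no assumption on $\det C$.

\begin{theorem}[Theorem~\ref{thm:categorification} and Corollary~\ref{cor:positivity}]
Let $C$ be any symmetric generalized Cartan matrix. Then $\dot\B$ consists of the classes of the self-dual indecomposable $1$-morphisms of the Kac--Moody $2$-category over $\C$. All structure constants of $\dot\B$, for multiplication and for comultiplication, lie in $\mathbb N[q^{\pm1}]$.
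\end{theorem}

The statement on comultiplication follows quickly from the realization of \cite{FH}. The main point is the statement on multiplication.

Section~\ref{sec:bases} recalls canonical bases and the two kinds of cells. Section~\ref{sec:thickening} proves the comparison theorem. Section~\ref{sec:cluster} treats cluster monomials and gives an example, and Section~\ref{sec:positivity} proves positivity. The facts about $2$-categories that we use are stated in Appendix~\ref{sec:appendix}.

\section{Canonical bases and cells}\label{sec:bases}

\subsection{Modified quantum groups}

We follow \cite{Lu}, writing $q$ for Lusztig's $v$. Let $P$ be the weight lattice of a realization of $C$, with dominant cone $P^+$, simple coroots $h_i$ and fundamental weights $\varpi_i$. Fix symmetrizing integers $d_i$ and put $(\alpha_i,\lambda)=d_i\lambda_i$, where $\lambda_i=\langle h_i,\lambda\rangle$. The Weyl group is $W$.

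Let $\f$ be Lusztig's algebra, with generators $\theta_i$ and canonical basis $\B$. We write $|x|$ for the degree of $x\in\f$, and $x^\pm$ for its images in $U^\pm$. The coproduct of $U$ is
\[
E_i\mapsto E_i\otimes1+K_i\otimes E_i,\qquad
F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i ,
\]
where $K_i$ acts in weight $\lambda$ by $q^{(\alpha_i,\lambda)}$. Let $r:\f\to\f\otimes\f$ be Lusztig's coproduct followed by the flip. It sends $\theta_i$ to $\theta_i\otimes1+1\otimes\theta_i$ and is multiplicative for the rule
$(x_1\otimes x_2)(y_1\otimes y_2)=q^{(|x_1|,|y_2|)}x_1y_1\otimes x_2y_2$.
If $r(x)=\sum x_1\otimes x_2$, then for weight vectors $m,m'$ we have
\begin{equation}\label{eq:action}
x^-(m\otimes m')=\sum q^{-(|x_1|,\wt m')}\,x_1^-m\otimes x_2^-m'.
\end{equation}

For $\lambda,\mu\in P^+$, let $V(\lambda)$ and $V(-\mu)$ be the simple highest and lowest weight modules. Their extremal canonical basis vectors are denoted by $\eta_{w\lambda}$ and $\xi_{-w\mu}$. The subspaces $V_v(-\mu)=U^-\xi_{-v\mu}$, for $v\in W$, form a directed family with union $V(-\mu)$.

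The module $V(-\mu)\otimes V(\lambda)$ is generated by $\xi_{-\mu}\otimes\eta_\lambda$. It has an involution $\Psi$ that fixes this vector and satisfies $\Psi(am)=\bar a\Psi(m)$. Let $\mathcal L$ be the $\Z[q^{-1}]$-span of the pure tensors of canonical basis vectors. Each class in $\mathcal L/q^{-1}\mathcal L$ has exactly one $\Psi$-invariant lift to $\mathcal L$, and the lifts of the pure tensors form the canonical basis \cite[24.3.3]{Lu}.

Call a linear map \emph{based} if it sends each basis element to a basis element or to zero, and no two basis elements have the same nonzero image.

\begin{theorem}\label{thm:recall}
\leavevmode
\begin{enumerate}
\item \cite[25.2.1]{Lu} The map $\dot U\to V(-\mu)\otimes V(\lambda)$, $a\mapsto a(\xi_{-\mu}\otimes\eta_\lambda)$, is based. Each $b\in\dot\B$ has nonzero image for suitable $\lambda,\mu$.
\item \cite[\S8.2]{K2} The maps $a\mapsto a\eta_{w\lambda}$ and $a\mapsto a\xi_{-w\mu}$ on $\dot U$ are based. In particular, so are the maps $x\mapsto x^-\eta_{w\lambda}$ and $x\mapsto x^-\xi_{-w\mu}$ on $\f$.
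\item \cite[\S3.2]{K1} For a reduced word $(j_1,\dots,j_l)$ of $w$, the span $\f_w$ of the monomials $\theta_{j_1}^{a_1}\cdots\theta_{j_l}^{a_l}$ depends only on $w$ and is spanned by a subset of $\B$. The $\f_w$ form a directed family with union $\f$.
\end{enumerate}
\end{theorem}

We denote dual basis elements by $b^*$.

\subsection{Unipotent cells}

Let $G$ be the minimal Kac--Moody group, with subgroups $B^\pm$, $N^\pm$, transpose $g\mapsto g^{\mathsf t}$, and $y_i(t)=\exp(tf_i)$. When $G$ acts, modules are specialized at $q=1$. Choose the standard lifts $\bar w$, so that $\bar w\eta_\lambda=\eta_{w\lambda}$. The generalized minors are $\Delta_{a\lambda,b\lambda}(g)=(\eta_{a\lambda},g\eta_{b\lambda})$, where $(\ ,\ )$ is the contravariant form.

The unipotent cell of $w$ is $N^w=N^-\cap B^+wB^+$. Let $\PP_w$ be the group generated by the functions $\Delta_{w\varpi_i,\varpi_i}$ on $N^w$. The \emph{twist} is the automorphism $\tw$ of $N^w$ defined by $\tw(m)B^+=m^{\mathsf t}\bar wB^+$. Fix a reduced word $(j_1,\dots,j_l)$ of $w$ and put $w_k=s_{j_1}\cdots s_{j_k}$.

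\begin{theorem}\label{thm:unipotent}
The following hold for every symmetrizable $C$.
\begin{enumerate}
\item \cite{KO} The products of the functions $b^*$, $b\in\B\cap\f_w$, with elements of $\PP_w$ form a basis $\mathcal B^w$ of $\C[N^w]$. The other $b^*$ vanish on $N^w$. The twist permutes $\mathcal B^w$.
\item \cite{GLS}, \cite[\S7]{GY2} The ring $\C[N^w]$ is generated by $\PP_w$ and the minors $\Delta_{w_k\varpi_{j_k},w_{k-1}\varpi_{j_k}}$. It is a cluster algebra whose group of frozen Laurent monomials is $\PP_w$. For each $0\le e\le l$, one of its extended clusters consists of
\begin{equation}\label{eq:unipotent-cluster}
\Delta_{w\varpi_{j_k},\,w_{k-1}\varpi_{j_k}}\quad(k\le e),\qquad
\Delta_{w_k\varpi_{j_k},\,w_e\varpi_{j_k}}\quad(k>e).
\end{equation}
\item \cite{KKKO,Q1,Mc} All cluster monomials belong to $\mathcal B^w$.
\end{enumerate}
The same statements hold, up to powers of $q^{1/2}$, for the quantum unipotent cell. This is the localization of the graded dual of the coalgebra $\f_w$ at the frozen quantum minors, and the quantum twist is an algebra automorphism of it.
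\end{theorem}

The products $n=y_{j_1}(\tau_1)\cdots y_{j_l}(\tau_l)$, with $\tau_k\in\C^\times$, form a dense torus in $N^w$. For such a product, define a character of $P$ by
\[
\chi_n(\lambda)=\prod_k\tau_k^{\langle h_{j_k},\,s_{j_{k+1}}\cdots s_{j_l}\lambda\rangle}.
\]
It is standard that $\Delta_{w\lambda,\lambda}(n)=\chi_n(\lambda)$ for dominant $\lambda$. Thus $\PP_w$ consists of the functions $n\mapsto\chi_n(\lambda)$, $\lambda\in P$. The following is a form of the Chamber Ansatz.

\begin{lemma}\label{lem:chamber}
Let $n_k$ be the product of the first $k$ factors of $n$. If $p\in N^+$ and $p\bar wB^+=nB^+$, then
$p\,\eta_{w_k\lambda}=\chi_{n_k}(\lambda)^{-1}n_k\eta_\lambda$ for all $\lambda\in P^+$.
\end{lemma}

\begin{proof}
There is only one flag in relative position $w_k$ to $B^+$ from which $nB^+$ has relative position $w_k^{-1}w$. Both $p\bar w_kB^+$ and $n_kB^+$ have this property, so the two vectors are proportional. Compare their coefficients of $\eta_{w_k\lambda}$.
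\end{proof}

Taking $p=m^{\mathsf t}$ for $m=\tw^{-1}(n)$ gives
\begin{equation}\label{eq:twisted-minor}
\Delta_{w_k\lambda,\,a\lambda}(m)=\chi_{n_k}(\lambda)^{-1}(\eta_{a\lambda},n_k\eta_\lambda)\qquad(a\in W).
\end{equation}
In particular, the twist inverts each element of $\PP_w$.

\subsection{Double Bruhat cells}\label{sec:bruhat}

Assume that $\det C\ne0$, so that $P=\bigoplus_i\Z\varpi_i$. For $b\in\dot\B$, choose $\lambda,\mu$ with $b(\xi_{-\mu}\otimes\eta_\lambda)\ne0$. The dual canonical function $b^*$ on $G$ is the coefficient of this basis vector in $g(\xi_{-\mu}\otimes\eta_\lambda)$. It does not depend on the choice.

The map $g\mapsto(g\eta_{\varpi_i},g\xi_{-\varpi_i})_{i\in I}$ is a closed embedding of $G$ \cite{KP}. Hence $\C[G^{u,v}]$ is generated by the coordinates of these vectors, which are dual canonical functions, together with the inverses of
\begin{equation}\label{eq:extremal}
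(\eta_{u\varpi_i},g\eta_{\varpi_i}),\qquad(\xi_{-v\varpi_i},g\xi_{-\varpi_i}).
\end{equation}

Put $z=v^{-1}$. Choose reduced words $(i_1,\dots,i_e)$ of $u$ and $(j_1,\dots,j_f)$ of $z$, with partial products $u_k$ and $z_k$. Let $\PP^{u,v}$ be the group generated by the minors $\Delta_{u\varpi_i,\varpi_i}$ and $\Delta_{\varpi_i,z\varpi_i}$.

\begin{theorem}[{\cite[Theorem~2.10]{BFZ}, \cite{Wi}}]\label{thm:bruhat}
The variety $G^{u,v}$ is irreducible of dimension $e+|I|+f$. Its coordinate ring is an upper cluster algebra whose group of frozen Laurent monomials is $\PP^{u,v}$. One of its extended clusters consists of
\begin{equation}\label{eq:bruhat-cluster}
\Delta_{u_{k-1}\varpi_{i_k},\,z\varpi_{i_k}}\ \ (k\le e),\qquad
\Delta_{u\varpi_i,\,\varpi_i}\ \ (i\in I),\qquad
\Delta_{u\varpi_{j_k},\,z_k\varpi_{j_k}}\ \ (k\le f).
\end{equation}
\end{theorem}

This is the seed of the double reduced word in which the letters of $u$ come first. We will not need its exchange matrix.

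\section{Thickening and comparison of bases}\label{sec:thickening}

\subsection{Thickening and tensor products}

Let $\widetilde I=I\sqcup\{i'\mid i\in I\}$. Extend $C$ to $\widetilde C$ by
\[
\widetilde c_{ij'}=\widetilde c_{j'i}=-\delta_{ij},\qquad
\widetilde c_{i'j'}=2\delta_{ij},\qquad d_{i'}=d_i .
\]
Objects attached to $\widetilde C$ carry a tilde, and its fundamental weights are written $\Lambda_a$. For $\lambda\in P^+$ put
\[
\theta_\lambda=\prod_i\theta_{i'}^{(\lambda_i)},\qquad
\lambda^\sharp=\sum_i\lambda_i\Lambda_{i'} .
\]
Note that $(|x|,|\theta_\lambda|)=-(|x|,\lambda)$ for $x\in\f$.

For $u,z\in W$, the product $ucz$ is reduced. Indeed, the inversions of $cz$ are the roots $\alpha_{i'}$ and the roots $c\beta$, where $\beta$ is an inversion of $z$, and none of these is supported on $I$. By Theorem~\ref{thm:recall}(3), the subspace $\f\theta_\lambda\f$ of $\widetilde\f$ is therefore spanned by a subset of $\widetilde\B$.

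In symmetric type the next result is due to Fang--He \cite{FH}, building on \cite{Li,FL}. We give a proof for all symmetrizable types.

\begin{proposition}\label{pro:based}
Let $\lambda,\mu\in P^+$ and $v\in W$. There is a based map
\[
\pi:\f\theta_\lambda\f\longrightarrow V(-\mu)\otimes V(\lambda),\qquad
x\theta_\lambda y\longmapsto x^-(y^-\xi_{-v\mu}\otimes\eta_\lambda),
\]
with image $V_v(-\mu)\otimes V(\lambda)$.
\end{proposition}

\begin{proof}
The extremal vector $\theta_\lambda^-\eta_{\lambda^\sharp}\in\widetilde V(\lambda^\sharp)$ generates a copy of $V(\lambda)$ under the $E_i,F_i$ with $i\in I$. By Theorem~\ref{thm:recall}(2), the inclusion of this copy is based.

For $a\in\f\theta_\lambda\f$, write $r(a)=\sum a_1\otimes a_2$ with homogeneous terms. Let $\rho(a)$ be the sum of the $a_1\otimes a_2^-\eta_{\lambda^\sharp}$ for which $a_1\in\f$. Since $F_i\eta_{\lambda^\sharp}=0$ for $i\in I$, we have
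\[
\rho(x\theta_\lambda y)=\sum q^{-(|x_1|,\lambda)}x_1y\otimes x_2^-\eta_\lambda\ \in\ \f\otimes V(\lambda).
\]
By \eqref{eq:action}, $\pi$ is obtained from $\rho$ by applying $x\mapsto x^-\xi_{-v\mu}$ to the first factor. So $\pi$ is well defined. Its image is the $U^-$-module generated by $V_v(-\mu)\otimes\eta_\lambda$. This is $V_v(-\mu)\otimes V(\lambda)$, by induction on the weight of the second factor.

Fix a degree in $\widetilde\f$, and let $\Lambda$ be so dominant that $a\mapsto a^-\eta_\Lambda$ is injective up to that degree. The embedding
$\widetilde V(\Lambda+\lambda^\sharp)\to\widetilde V(\Lambda)\otimes\widetilde V(\lambda^\sharp)$
preserves the $\Z[q^{-1}]$-lattices and induces an embedding of crystals \cite[20.2, 25.1.2]{Lu}. By \eqref{eq:action}, $\rho(a)$ is the part of $a^-(\eta_\Lambda\otimes\eta_{\lambda^\sharp})$ whose first factor lies in $U^-\eta_\Lambda$. So for $\widetilde b\in\widetilde\B\cap\f\theta_\lambda\f$, the element $\rho(\widetilde b)$ lies in the lattice and is congruent modulo $q^{-1}$ to a pure tensor of basis elements or to zero. No pure tensor occurs twice. By Theorem~\ref{thm:recall}(2), the same holds for the elements $\pi(\widetilde b)$.

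Finally, $x^+\xi_{-\mu}\otimes\eta_\lambda=x^+(\xi_{-\mu}\otimes\eta_\lambda)$, so $\Psi(m\otimes\eta_\lambda)=\bar m\otimes\eta_\lambda$ for all $m\in V(-\mu)$. Hence $\Psi\pi(a)=\pi(\bar a)$. Thus $\pi(\widetilde b)$ is $\Psi$-invariant, and it is a canonical basis element or zero.
\end{proof}

\subsection{Comultiplication}

Let $\lambda=\lambda^1+\lambda^2$ and $\mu=\mu^1+\mu^2$ be sums of dominant weights. By \cite[23.3]{Lu} there is a $U$-linear map
\[
\delta:V(-\mu)\otimes V(\lambda)\longrightarrow
V(-\mu^1)\otimes V(\lambda^1)\otimes V(-\mu^2)\otimes V(\lambda^2)
\]
that sends the generator to the tensor product of the generators. By Theorem~\ref{thm:recall}(1), its matrix entries in the canonical bases are structure constants of the comultiplication of $\dot U$. Let $\pi,\pi^1,\pi^2$ be the maps of Proposition~\ref{pro:based} for a common $v$. Let $r'$ be the component of $r$ that maps $\f\theta_\lambda\f$ to $\f\theta_{\lambda^1}\f\otimes\f\theta_{\lambda^2}\f$.

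\begin{proposition}\label{pro:coproduct}
In each pair of weights of the target, $\delta\pi$ is a power of $q$ times $(\pi^1\otimes\pi^2)r'$.
\end{proposition}

\begin{proof}
Suppose that the embedding $V(-\mu)\to V(-\mu^1)\otimes V(-\mu^2)$ sends $m$ to $\sum m_1\otimes m_2$. Writing $m=x^+\xi_{-\mu}$, we obtain
\[
\delta(m\otimes\eta_\lambda)=\sum q^{(\wt m_2+\mu^2,\lambda^1)}\,m_1\otimes\eta_{\lambda^1}\otimes m_2\otimes\eta_{\lambda^2}.
\]
The embedding sends $\xi_{-v\mu}$ to $\xi_{-v\mu^1}\otimes\xi_{-v\mu^2}$. Apply \eqref{eq:action} first to $y$ and then to $x$. This shows that $\delta\pi(x\theta_\lambda y)$ is the sum of the terms
$q^{A}\,\pi^1(x_1\theta_{\lambda^1}y_1)\otimes\pi^2(x_2\theta_{\lambda^2}y_2)$, where
\begin{align*}
A&=A'+(\mu^2-v\mu^2,\lambda^1)+(|x_1|+|y_1|,v\mu^2),\\
A'&=(|x_1|,|y_2|)-(|x_1|,\lambda^2)-(|y_2|,\lambda^1).
\end{align*}
The corresponding exponent in $r'(x\theta_\lambda y)$ is $A'+\sum_id_i\lambda^1_i\lambda^2_i$. The difference of the two exponents depends only on $|x_1|+|y_1|$.
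\end{proof}

\subsection{The comparison isomorphism}

We use the notation of Section~\ref{sec:bruhat} and put $w=ucz$. Let $\mathbb T\subset\widetilde N^w$ be the dense torus of products
\[
n=x\,\theta(t)\,y,\qquad\theta(t)=\prod_iy_{i'}(t_i),
\]
where $x\in N^u$ and $y\in N^z$ are products along the chosen words. Put $h(t)=\prod_i\alpha_i^\vee(t_i)$ and $t^\sigma=\prod_it_i^{\sigma_i}$.

Let $\Lambda$ be a weight for $\widetilde C$. Define $\kappa,\sigma\in P$ by $\kappa_i=\langle h_i,\Lambda\rangle$ and $\sigma_i=\langle h_{i'},z\Lambda\rangle$. Every pair $(\kappa,\sigma)$ arises in this way. The weight $cz\Lambda$ restricts to $z\kappa+\sigma$, so $\chi_n(\Lambda)$ equals
\begin{equation}\label{eq:frozen}
D(\kappa,\sigma):=\chi_y(\kappa)\,t^\sigma\,\chi_x(z\kappa+\sigma).
\end{equation}
Hence $\PP_w=\{D(\kappa,\sigma)\mid\kappa,\sigma\in P\}$.

Write $y=p_0\bar zb_0$ with $p_0\in N^+$ and $b_0\in B^+$. Then $\bar zb_0\bar z^{-1}\in p_1B^-$ for some $p_1\in N^+\cap\bar zN^+\bar z^{-1}$. The element $p=p_0p_1\in N^+$ satisfies
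\begin{equation}\label{eq:p}
pB^-=y\bar z^{-1}B^-,\qquad p\bar zB^+=yB^+,
\end{equation}
and it is determined by the first equality. Define
\[
\gamma:\mathbb T\longrightarrow G^{u,v},\qquad\gamma(n)=x\,p\,h(t).
\]
The image lies in $G^{u,v}$ because $x\in B^+uB^+$ and $p\in B^-vB^-$.

\begin{lemma}\label{lem:formulas}
Let $g=\gamma(n)$ and $m=\tw^{-1}(n)$.
\begin{enumerate}
\item $g\eta_\lambda=t^\lambda x\eta_\lambda$ and $g\xi_{-\mu}=D(-v\mu,\mu)^{-1}xy\,\xi_{-v\mu}$.
\item $\Delta_{u\lambda,\lambda}(g)=D(0,\lambda)$ and $\Delta_{\lambda,z\lambda}(g)=D(-\lambda,z\lambda)$.
\item For $a\in W$, $i\in I$ and $k\le f$, there is $\sigma\in P$, independent of $n$, such that
$\Delta_{a\varpi_i,z_k\varpi_i}(g)=D(0,\sigma)\,\Delta_{ucz_k\Lambda_i,\,a\Lambda_i}(m)$.
\item $g\,\theta(1)\,\bar z\widetilde B^+=n\widetilde B^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first formula in (1) is clear, and it gives the first formula in (2). By \eqref{eq:p}, $y\xi_{-v\mu}$ is a multiple of $p\xi_{-\mu}$. The factor is $(y^{\mathsf t}\xi_{-\mu},\xi_{-v\mu})$. Now $y^{\mathsf t}$ is a product along a reduced word of $v$, so the monomial formula for extremal minors shows that this factor is $\chi_y(-v\mu)$. Since $D(-v\mu,\mu)=\chi_y(-v\mu)t^\mu$, this proves (1).

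Let $y'$ be the product of the first $k$ factors of $y$. Lemma~\ref{lem:chamber} and \eqref{eq:p} give
\begin{equation}\label{eq:minor-g}
\Delta_{a\lambda,z_k\lambda}(g)=t^{z_k\lambda}\chi_{y'}(\lambda)^{-1}(\eta_{a\lambda},xy'\eta_\lambda).
\end{equation}
The case $a=1$, $k=f$ completes (2).

Next apply \eqref{eq:twisted-minor} to $n'=x\theta(t)y'$. Since $a\in W$, the factor $\theta(t)$ does not contribute to the coefficient of $\eta_{a\Lambda_i}$. Thus $(\eta_{a\Lambda_i},n'\eta_{\Lambda_i})=(\eta_{a\varpi_i},xy'\eta_{\varpi_i})$. As in \eqref{eq:frozen},
\[
\chi_{n'}(\Lambda_i)=\chi_{y'}(\varpi_i)\,t^{\sigma'}\chi_x(z_k\varpi_i+\sigma'),
\qquad\sigma'_j=\langle h_{j'},z_k\Lambda_i\rangle .
\]
Comparison with \eqref{eq:minor-g} proves (3), with $\sigma=z_k\varpi_i+\sigma'$.

Finally, $h(t)\theta(1)=\theta(t)h(t)$, and $p$ commutes with $\theta(t)$ because $[e_j,f_{i'}]=0$ for $j\in I$. So $g\theta(1)\bar z\widetilde B^+=x\theta(t)p\bar z\widetilde B^+$, and (4) follows from \eqref{eq:p}.
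\end{proof}

\begin{theorem}\label{thm:comparison}
The pullback $\gamma^*$ is an isomorphism $\C[G^{u,v}]\to\C[\widetilde N^w]$. It maps $\PP^{u,v}$ onto $\PP_w$ and $\mathcal B^{u,v}$ onto $\mathcal B^w$. Up to factors in $\PP_w$, it maps the extended cluster \eqref{eq:bruhat-cluster} to the pullback under $\tw^{-1}$ of the extended cluster \eqref{eq:unipotent-cluster} with $e=\ell(u)$.
\end{theorem}

\begin{proof}
The pairs $(0,\lambda)$ and $(-\lambda,z\lambda)$ generate $P\times P$, so Lemma~\ref{lem:formulas}(2) gives $\gamma^*\PP^{u,v}=\PP_w$. The variable of \eqref{eq:unipotent-cluster} at the letter $i'$ is $\Delta_{w\Lambda_{i'},\Lambda_{i'}}$, and its value at $m$ is $D(0,\varpi_i)^{-1}=\Delta_{u\varpi_i,\varpi_i}(g)^{-1}$. Lemma~\ref{lem:formulas}(3) matches the remaining variables up to monomials in these. This proves the last assertion. It also shows that the pullbacks of \eqref{eq:bruhat-cluster} are algebraically independent. So $\gamma$ is dominant and $\gamma^*$ is injective.

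Expand $n=\sum\widetilde b^*(n)\,\widetilde b$ in the completed enveloping algebra, with $\widetilde b\in\widetilde\B$. The part of $n$ of degree $\lambda_i$ in each $f_{i'}$ is $t^\lambda x\theta_\lambda y$. Apply $\pi$ at $q=1$ and use Lemma~\ref{lem:formulas}(1). We obtain
\begin{equation}\label{eq:key}
g(\xi_{-\mu}\otimes\eta_\lambda)
=D(-v\mu,\mu)^{-1}\sum_{\widetilde b\in\widetilde\B\cap\f\theta_\lambda\f}\widetilde b^*(n)\,\pi(\widetilde b).
\end{equation}
Let $b\in\dot\B$ with $b(\xi_{-\mu}\otimes\eta_\lambda)\ne0$. By Proposition~\ref{pro:based}, this vector equals $\pi(\widetilde b)$ for at most one $\widetilde b$. So $\gamma^*b^*$ is either $D(-v\mu,\mu)^{-1}\widetilde b^*$ or zero. Hence $\gamma^*\mathcal B^{u,v}\subset\mathcal B^w$.

By Lemma~\ref{lem:formulas}(1), the functions \eqref{eq:extremal} pull back to elements of $\PP_w$. Therefore $\gamma^*$ maps $\C[G^{u,v}]$ into $\C[\widetilde N^w]$. A monomial in the coordinates of the vectors $g\eta_{\varpi_i}$ and $g\xi_{-\varpi_i}$ is a linear function of some $g(\xi_{-\mu}\otimes\eta_\lambda)$. For $g\in G^{u,v}$ this vector stays in a finite-dimensional subspace. So $\mathcal B^{u,v}$ spans $\C[G^{u,v}]$.

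It remains to prove surjectivity. By Theorem~\ref{thm:unipotent}(2), $\C[\widetilde N^w]$ is generated by $\PP_w$ and functions of the form $n\mapsto(\eta_{w_{k-1}\Lambda},m^{\mathsf t}\eta_{w_k\Lambda})$. These are regular functions of the point $m^{\mathsf t}\bar w\widetilde B^+=n\widetilde B^+$ of the Schubert cell of $w$. Since $ucz$ is reduced, $g\mapsto g\theta(1)\bar z\widetilde B^+$ is a morphism from $G^{u,v}$ to this cell. By Lemma~\ref{lem:formulas}(4), the generators lie in the image of $\gamma^*$.

Thus $\gamma^*$ is an isomorphism. It maps the spanning set $\mathcal B^{u,v}$ into the basis $\mathcal B^w$, and hence onto it.
\end{proof}

\section{Cluster monomials}\label{sec:cluster}

\subsection{Comparison of mutations}

The next lemma lets us avoid computing exchange matrices. It says that the identity map is a quasi-isomorphism in the sense of Fraser \cite{Fr}.

\begin{lemma}\label{lem:mutation}
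Consider two seeds of geometric type in the fraction field of a domain $R$, with the same group $\PP$ of frozen Laurent monomials. Suppose that, for each seed, $R$ lies between the cluster algebra and the upper cluster algebra. If the two clusters agree up to factors in $\PP$, then they still do after any sequence of mutations.
\end{lemma}

\begin{proof}
It suffices to treat one mutation, at $x_k$. Let $L=\C[\PP][x_j^{\pm1}\mid j\ne k]$, and let $Q_1,Q_2\in L$ be the two exchange binomials. Put $x_k'=Q_1/x_k$. Then
\[
(Q_2/Q_1)\,x'_k=Q_2/x_k\in R\subset L[(x_k')^{\pm1}],
\]
so $Q_2/Q_1\in L$. By symmetry, $Q_2/Q_1$ is a unit of $L$, that is, a scalar times a Laurent monomial. Setting all variables equal to $1$ shows that the scalar is $1$. Both binomials are polynomials in the mutable variables and are divisible by none of them. Hence $Q_2/Q_1\in\PP$.
\end{proof}

\begin{theorem}\label{thm:cluster}
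Every cluster monomial of $\C[G^{u,v}]$ belongs to $\mathcal B^{u,v}$. If $G$ is of finite type, every cluster monomial of $\C[G^{w_0,w_0}]$ equals $b^*$ for some $b\in\dot\B$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:mutation} to the two seeds of $\C[\widetilde N^w]$ in Theorem~\ref{thm:comparison}. If $\varphi$ is a cluster monomial of $\C[G^{u,v}]$, then $\gamma^*\varphi$ is an element of $\PP_w$ times the pullback of a cluster monomial under $\tw^{-1}$. So $\gamma^*\varphi\in\mathcal B^w$ by Theorem~\ref{thm:unipotent}. This proves the first assertion.

Let $G$ be of finite type and $u=v=w_0$. The ring $\C[G]$ is factorial, the minors \eqref{eq:bruhat-cluster} are pairwise nonassociate primes, and $\C[G^{w_0,w_0}]$ is obtained by inverting the frozen ones. No frozen variable occurs in the denominator of the Laurent expansion of $\varphi$ \cite[Proposition~11.2]{FZ2}. Hence $\varphi\in\C[G]$. The dual canonical basis of $\C[G]$ is a subset of the basis $\mathcal B^{w_0,w_0}$. Since $\varphi$ belongs to this basis and lies in the span of the subset, it belongs to the subset.
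\end{proof}

\subsection{Quantum cluster monomials}

Let $G$ be of finite type and $u=v=w_0$. Let $\mathcal O_q(G)$ be the $\mathbb Q(q^{1/2})$-span of the elements $b^*$, $b\in\dot\B$, with the product dual to the comultiplication. The quantum minors belong to this basis by Theorem~\ref{thm:recall}(2). The quantum minors corresponding to \eqref{eq:bruhat-cluster} form the quantum seed of Berenstein--Zelevinsky \cite{BZ}.

\begin{theorem}\label{thm:quantum}
Every quantum cluster monomial of this seed is a power of $q^{1/2}$ times $b^*$ for some $b\in\dot\B$.
\end{theorem}

\begin{proof}
For a cluster monomial $\varphi$, let $\varphi_q$ be the basis element that specializes to it. Let $\widetilde b^*$ be the element attached to $\varphi_q$ by \eqref{eq:key}. Basis elements are determined by their specializations. So, up to a frozen factor and a power of $q^{1/2}$, the element $\widetilde b^*$ is the image of the corresponding quantum cluster monomial under the inverse quantum twist.

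Here $\widetilde\f_w=\bigoplus_\lambda\f\theta_\lambda\f$, and all the maps $\pi$ are surjective. By Proposition~\ref{pro:coproduct}, a product of two basis elements of $\mathcal O_q(G)$ has the same nonzero coefficients as a product of the attached elements in the quantum unipotent cell, up to a common power of $q$. Theorem~\ref{thm:unipotent} now has two consequences. If $\varphi$ and $\varphi'$ are monomials in one extended cluster, then $\varphi_q\varphi'_q\in q^{\Z}(\varphi\varphi')_q$. If $xx'=\varphi+\varphi'$ is an exchange relation, then $x_qx'_q\in q^{\Z}\varphi_q+q^{\Z}\varphi'_q$. In both cases the basis elements on the right are identified by setting $q=1$.

The bar involution turns the coproduct of $U$ into the opposite coproduct, conjugated by the operator $q^{(\wt,\wt)}$. Rescale the dual involution on elements of left and right weights $\lambda,\lambda'$ by $q^{\pm((\lambda,\lambda)-(\lambda',\lambda'))/2}$. For one choice of sign this gives an anti-automorphism $\omega$ of $\mathcal O_q(G)$ that inverts $q^{1/2}$. It multiplies each $b^*$ by a power of $q$ and fixes the quantum minors. Hence it fixes the normalized Laurent monomials of every quantum seed.

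We now use induction on the number of mutations. Suppose that the theorem holds for a seed. A mutated quantum variable has the form $X'=M_++M_-$, with distinct normalized Laurent monomials $M_\pm$ in this seed. By the second consequence above, $x'_q=q^{a}M_++q^{a'}M_-$ for some $a,a'\in\frac12\Z$. Since $\omega(x'_q)$ is proportional to $x'_q$, we get $a=a'$. So $X'=q^{-a}x'_q$. The first consequence extends this to all monomials in the new seed.
\end{proof}

\begin{example}[Type $A_1$]
Let $G=SL_2$ and $u=v=s_1$. Then $\widetilde G=SL_3$, and $w$ is the longest element. For $n=y_1(a)y_{1'}(t)y_1(b)$ we find
\[
\gamma(n)=\begin{pmatrix}t&(bt)^{-1}\\ at&(a+b)(bt)^{-1}\end{pmatrix}.
\]
The cell $\widetilde N^w$ has frozen variables $at,bt$ and cluster variables $t,a+b$. Its exchange relation $t(a+b)=at+bt$ becomes $g_{11}g_{22}=g_{12}g_{21}+1$. We recover the dual canonical basis of $\C[SL_2]$, which consists of the monomials in the $g_{ij}$ that do not contain both $g_{11}$ and $g_{22}$.
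\end{example}

\section{Categorification and positivity}\label{sec:positivity}

In this section $C$ is any symmetric generalized Cartan matrix. We use the $2$-category $\cU$ and the facts (U1)--(U4) of Appendix~\ref{sec:appendix}.

\subsection{A thickened $2$-representation}

Fix $\zeta\in P$, and choose $\mu\in P^+$ such that $\lambda=\zeta+\mu$ is dominant. Here one new vertex is enough. Extend $C$ to a symmetric matrix on $I\sqcup\{\infty\}$ by $c_{i\infty}=-\lambda_i$, and let $\widehat\cU$ be its $2$-category. Choose a weight $\nu$ with $\langle h_i,\nu\rangle=-\mu_i$ for $i\in I$. Then $\langle h_i,\nu-\alpha_\infty\rangle=\zeta_i$.

Let $\mathcal J$ be the ideal of morphisms in $\widehat\cU1_\nu$ that factor through sums of objects $Z\cF_i1_\nu$, with $Z$ arbitrary and $i\in I$. The quotient $\cM=\widehat\cU1_\nu/\mathcal J$ is a Krull--Schmidt category on which $\widehat\cU$ acts. It plays the role of the tensor product categories of \cite{W1}. Its graded Hom spaces are bounded below, so $K_0(\cM)$ is free over $\Z[q^{\pm1}]$ on the indecomposable objects up to shift. Define
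\[
\Phi:\cU1_\zeta\longrightarrow\cM,\qquad Y\longmapsto Y\cF_\infty1_\nu .
\]

\begin{lemma}\label{lem:low-degree}
Fix finitely many objects of $\cU1_\zeta$. If all $\mu_i$ are large enough, then on these objects $\Phi$ preserves indecomposability, is injective on morphisms of degree at most $0$, and reflects isomorphisms of degree $0$.
\end{lemma}

\begin{proof}
For $Y,Y'\in\cU1_\zeta$, the basis theorem gives an isomorphism
\begin{equation}\label{eq:base-change}
\HOM_{\widehat\cU}(Y\cF_\infty1_\nu,Y'\cF_\infty1_\nu)\cong\HOM_{\cU}(Y,Y')\otimes S,
\end{equation}
compatible with composition. Here $S$ is the polynomial ring generated by the dot on the strand $\infty$ and the bubbles of color $\infty$. Indeed, that strand is vertical and uncrossed in each minimal diagram, and bubbles of colors in $I$ slide through it unitriangularly.

The generators of $S$ have positive degree, and $\HOM_\cU(Y,Y)$ is bounded below. So the degree zero part of $\HOM_\cU(Y,Y)\otimes S_{>0}$ is a nilpotent ideal. Reducing modulo $S_{>0}$, we see that the three assertions hold before dividing by $\mathcal J$. It remains to show that $\mathcal J$ vanishes on \eqref{eq:base-change} in degrees at most $0$.

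Put $A=Y\cF_\infty1_\nu$ and $A'=Y'\cF_\infty1_\nu$. Consider homogeneous maps $A\to Z\cF_i1_\nu\to A'$. By the two adjunctions, they correspond to maps $A\cE_i\to Z\to A'\cE_i$. If $\phi$ is the composite of the latter two, then the composite of the former two is
\[
A\longrightarrow A\cE_i\cF_i1_\nu\xrightarrow{\ \phi\cF_i\ }A'\cE_i\cF_i1_\nu\longrightarrow A'.
\]
The outer maps are a unit and a counit, each of degree $1+\mu_i$. We have $\cF_\infty\cE_i\cong\cE_i\cF_\infty$. So by \eqref{eq:base-change} at the weight $\nu-\alpha_i$, the map $\phi$ lies in a graded space isomorphic to
\[
\HOM_\cU(Y\cE_i1_{\zeta-\alpha_i},Y'\cE_i1_{\zeta-\alpha_i})\otimes S .
\]
The lowest degree of this space does not depend on $\mu$. For large $\mu_i$, every nonzero composite therefore has positive degree.
\end{proof}

Let $v=s_{i_l}\cdots s_{i_1}$ be a reduced expression in $W$. Define objects of $\cM$ by
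\[
X_0=1_\nu,\qquad X_k=\cE_{i_k}^{(a_k)}X_{k-1},\qquad
a_k=\langle h_{i_k},s_{i_{k-1}}\cdots s_{i_1}\mu\rangle ,
\]
and put $X_v=X_l$.

\begin{lemma}\label{lem:extremal}
\leavevmode
\begin{enumerate}
\item The functor $Z\mapsto ZX_v$ from $1$-morphisms of $\widehat\cU$ to $\cM$ is full.
\item Given finitely many objects $Y$ of $\cU1_\zeta$, there is $v\in W$ such that every indecomposable summand of each $\Phi(Y)$ is a shift of a summand of some $ZX_v$, where $Z$ is a word in the $\cF_j$, $j\in I\sqcup\{\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
An object of $\cM$ with zero class is zero. For $i\in I$ we have $\cF_iX_0=0$, so the $\mathfrak{sl}_2$ relations give $\cF_i\cE_i^{\mu_i+1}X_0=0$. By adjunction, $\cE_i^{\mu_i+1}X_0$ has no nonzero endomorphisms, so it vanishes. Hence there is a map
\begin{equation}\label{eq:classes}
V(-\mu)\longrightarrow\mathbb Q(q)\otimes K_0(\cM),\qquad\xi_{-\mu}\longmapsto[X_0],
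\end{equation}
commuting with $E_i,F_i$ for $i\in I$. It sends the extremal vectors along our word to the classes $[X_k]$.

(1) The assertion is clear for $X_0$. Assume it for $X=X_{k-1}$, and put $X'=X_k$, $i=i_k$ and $a=a_k$. By \eqref{eq:classes}, $\cE_iX'=0$ and there is an isomorphism $\kappa:\cF_i^{(a)}X'\to X$. At the weight of $X'$, on which $h_i$ takes the value $a$, we have
\[
E_i^{(a)}F_i^{(a)}=1+\sum_{s>0}\genfrac{[}{]}{0pt}{}{a}{s}F_i^{(s)}E_i^{(s)}.
\]
So $1$ is a direct summand of $\cE_i^{(a)}\cF_i^{(a)}$, with a complement that kills $X'$. Its inclusion $\alpha$ and projection $\beta$ become inverse isomorphisms on $X'$. Let $\varepsilon$ be the automorphism $(\cE_i^{(a)}\kappa)\circ\alpha_{X'}$ of $X'$.

Take any $\phi:ZX'\to Z'X'$. By induction it comes from a $2$-morphism $\phi':Z\cE_i^{(a)}\to Z'\cE_i^{(a)}$. By naturality, the $2$-morphism
\[
(Z'\beta)\circ(\phi'\cF_i^{(a)})\circ(Z\alpha):Z\longrightarrow Z'
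\]
acts on $X'$ as $(Z'\varepsilon)^{-1}\circ\phi\circ(Z\varepsilon)$. As $\phi$ varies, these maps exhaust $\HOM(ZX',Z'X')$. This proves (1).

(2) Monomials with all $F$'s to the left of all $E$'s span $\dot U1_\zeta$. So we may assume that $Y=\cF_{\mathbf i}\cE_{\mathbf j}1_\zeta$ for words $\mathbf i,\mathbf j$ in $I$. Then $\Phi(Y)\cong\cF_{\mathbf i}\cF_\infty\cE_{\mathbf j}X_0$. Choose $v$ such that $V_v(-\mu)$ contains the finitely many vectors $E_{\mathbf j}\xi_{-\mu}$. By \eqref{eq:classes}, the class of $\cE_{\mathbf j}X_0$ is a $\mathbb Q(q)$-linear combination of classes $[\cF_{\mathbf k}X_v]$. Hence each indecomposable summand of $\cE_{\mathbf j}X_0$ occurs, up to shift, in some $\cF_{\mathbf k}X_v$. Now apply $\cF_{\mathbf i}\cF_\infty$.
\end{proof}

\subsection{The canonical basis}

\begin{theorem}\label{thm:categorification}
The classes of the self-dual indecomposable $1$-morphisms of $\cU$ form the canonical basis $\dot\B$.
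\end{theorem}

\begin{proof}
Let $Y,Y'\in\cU1_\zeta$ be self-dual and indecomposable, and let $\phi:Y\to Y'$ be nonzero of degree $d\le0$. We claim that $d=0$ and that $\phi$ is an isomorphism. Duality gives a nonzero map $\phi':Y'\to Y$ of the same degree.

Choose $\mu$ by Lemma~\ref{lem:low-degree}, and then $v$ by Lemma~\ref{lem:extremal}(2). By (U3) for $\widehat\cU$, each word in the $\cF_j$ is a sum of shifts of the objects $\cF_b$. By Lemma~\ref{lem:extremal}(1), the space $\HOM_\cM(\cF_bX_v,\cF_{b'}X_v)$ is a quotient of $\HOM(\cF_b,\cF_{b'})$. So it vanishes in negative degrees, and its nonzero elements of degree $0$ are isomorphisms. In particular, each $\cF_bX_v$ is indecomposable or zero.

The objects $\Phi(Y)$ and $\Phi(Y')$ are indecomposable, so they are shifts of some $\cF_bX_v$ and $\cF_{b'}X_v$. The nonzero maps $\Phi(\phi)$ and $\Phi(\phi')$ give maps between these two objects of degrees $d+s$ and $d-s$, for some $s\in\Z$. Both degrees are nonnegative. Hence $d=s=0$ and $\Phi(\phi)$ is an isomorphism. By Lemma~\ref{lem:low-degree}, so is $\phi$.

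The claim shows that $\HOM(Y,Y)$ vanishes in negative degrees. Its degree zero part is a finite-dimensional division algebra, and so equals $\C$. By (U2), the class $[Y]$ is integral and bar-invariant, and $([Y],[Y])\in1+q^{-1}\Z[[q^{-1}]]$. Lusztig's criterion \cite[26.3.1]{Lu} gives $[Y]\in\pm\dot\B$.

By (U4) these classes form a basis, so each element of $\dot\B$ occurs with exactly one sign. By \cite[25.2.1]{Lu}, each element of $\dot\B1_\zeta$ has coefficient $1$ in some $b_1^+b_2^-1_\zeta$ with $b_1,b_2\in\B$. This product is the class of the object $\cE_{b_1}\cF_{b_2}1_\zeta$, whose multiplicities are nonnegative. So all the signs are positive.
\end{proof}

\begin{corollary}\label{cor:positivity}
For every symmetric generalized Cartan matrix, the structure constants of $\dot\B$ for multiplication and comultiplication lie in $\mathbb N[q^{\pm1}]$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:categorification}, the constants for multiplication are graded multiplicities of indecomposable summands in composites of $1$-morphisms.

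For comultiplication, fix three elements of $\dot\B$. Choose the weights and the element $v$ in Proposition~\ref{pro:coproduct} so that the three elements give nonzero vectors in the images of $\pi,\pi^1,\pi^2$. These maps are based. So the structure constant is a power of $q$ times a structure constant of $r$ on $\widetilde\B$. Since $\widetilde C$ is symmetric, the latter lies in $\mathbb N[q^{\pm1}]$ \cite[14.4.13]{Lu}.
\end{proof}

\appendix
\section{Kac--Moody $2$-categories}\label{sec:appendix}

Let $C$ be symmetric, with all $d_i=1$, and orient its graph. Let $\cU$ be the idempotent completion of the graded $2$-category of Khovanov--Lauda and Rouquier over $\C$ \cite{KL,R,Br}. We use the geometric parameters $Q_{ij}(x,y)=\pm(x-y)^{-c_{ij}}$ given by the orientation. The $1$-morphisms of $\cU$ are summands of sums of shifted words in the $\cE_i$ and $\cF_i$. We write $\HOM$ for the graded space of $2$-morphisms. It is bounded below and finite-dimensional in each degree.

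The $1$-morphisms $\cE_i$ and $\cF_i$ are biadjoint up to shift. The unit $1_\nu\to\cE_i\cF_i1_\nu$ and the counit $\cE_i\cF_i1_\nu\to1_\nu$ both have degree $1-\langle h_i,\nu\rangle$. Reflecting diagrams in a horizontal axis gives a contravariant duality that fixes words and inverts shifts. We use four further facts.

\begin{enumerate}
\item[(U1)] \emph{Basis theorem} \cite{KL,W2}. Let $\Pi$ be the polynomial ring on the bubbles of positive degree, placed in the rightmost region. The space $\HOM$ between two words is free over $\Pi$. A basis is obtained by choosing one minimal diagram for each matching of the endpoints and placing any number of dots at a fixed point of each strand.

\item[(U2)] \emph{Grothendieck ring} \cite{KL,W2}. The split Grothendieck ring of $\cU$ is the integral form of $\dot U$, and the duality induces the bar involution. For self-dual $Y$,
\[
\sum_d\dim\HOM^d(Y,Y)\,q^{-d}=([Y],[Y])\sum_d\dim\Pi^d\,q^{-d},
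\]
where $(\ ,\ )$ is Lusztig's form \cite[26.1.2]{Lu}.

\item[(U3)] \emph{One half} \cite{VV,R}. Up to shift, the indecomposable summands of words in the $\cF_i$ are self-dual objects $\cF_b$ of class $b^-$, for $b\in\B$. The space $\HOM(\cF_b,\cF_{b'})$ vanishes in negative degrees and has dimension $\delta_{bb'}$ in degree $0$. The same holds for the $\cE_i$. These are the corresponding statements for quiver Hecke algebras, tensored with $\Pi$ by means of (U1).

\item[(U4)] \emph{Self-dual shifts} \cite{KL,W1}. Every indecomposable $1$-morphism has a self-dual shift.
\end{enumerate}

We recall why (U4) holds. An indecomposable $Y$ occurs, up to shift, in some $\cF_{b_1}\cE_{b_2}1_\zeta$ and in no shorter word. By (U1) and (U3), the degree zero endomorphisms of $\cF_{b_1}\cE_{b_2}1_\zeta$ are scalars modulo maps that factor through shorter words. So exactly one of its indecomposable summands occurs in no shorter word, and the duality fixes that summand.

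\end{document}
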